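\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\MSpin}{\mathrm{MSpin}}
\newcommand{\MSpinc}{\mathrm{MSpin}^c}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\Om}{\Omega}

\begin{document}
\title[The negative part of the Yamabe invariant]{Homotopy invariance of the negative part of the Yamabe invariant}
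\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $n\geq 5$ and let
$$
\si(M):=\sup_g\ \inf_{h\in[g]}\ \Vol(M,h)^{-\frac{n-2}{n}}\int_M\Scal_h\,dv_h
$$
be its Yamabe invariant. We prove that $\min(\si(M),0)$ depends only on the homotopy type of $M$. This is false in dimension $4$, and it is false for $\si(M)$ itself. The proof combines the surgery formula for $\si$ with a bordism theorem: a spin bordism class whose image in ordinary homology is zero is represented by a manifold with an $\cF$-structure. Among the applications, $\si(M)\geq 0$ for every spin manifold of dimension $n\geq5$ which is inessential or has abelian fundamental group.
\end{abstract}
\maketitle


\tableofcontents

\section{Introduction}

\noindent\textbf{The Yamabe invariant $\si(M)$ and its negative part}\\
Let $M$ be a closed connected smooth manifold of dimension $n\geq3$. The \emph{Yamabe constant} of a metric $g$ and the \emph{Yamabe invariant} of $M$ are
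$$
\mu(M,g):=\inf_{h\in[g]}\Vol(M,h)^{-\frac{n-2}{n}}\int_M\Scal_h\,dv_h,
\qquad
\si(M):=\sup_g\mu(M,g).
$$
One has $\si(M)>0$ exactly when $M$ has a metric of positive scalar curvature. This paper is about the number
$$
y(M):=\big|\min(\si(M),0)\big|^{n/2},
$$
which we extend to disconnected manifolds by summing over the components. It is also the infimum of $\int_M|\Scal_g|^{n/2}dv_g$ over all metrics, see \cite{lebrun:99}.

The main tool for estimating $y$ is the following surgery formula. It gathers results of Gromov--Lawson \cite{gromov.lawson}, Schoen--Yau \cite{schoen.yau}, Kobayashi \cite{kobayashi} and Petean--Yun \cite{petean.yun}.

\begin{thm}\label{surgery}
If $N$ is obtained from a closed $n$-manifold $M$ by a surgery of dimension $0\leq k\leq n-3$, then $y(N)\leq y(M)$.
\end{thm}

\noindent Ammann, Dahl and Humbert \cite{adh} gave a quantitative version for positive values of $\si$, and El Sayed \cite{elsayed} proved one for the second Yamabe invariant. From Theorem \ref{surgery}, Petean \cite{petean} and Botvinnik--Rosenberg \cite{botvinnik.rosenberg} deduced respectively the two cases of

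\begin{thm}\label{known}
Let $M$ be closed and connected of dimension $n\geq5$. If $\pi_1(M)$ is trivial, or has odd order and abelian Sylow subgroups, then $\si(M)\geq0$.
\end{thm}

\noindent One cannot expect $y$ to vanish for all fundamental groups. Gromov conjectured that it is bounded below by a positive multiple of the simplicial volume, and a proof is given in the recent preprint \cite{openai}, which we do not use.

Does $y(M)$ depend on the smooth structure of $M$? In dimension $4$ it does: by the work of LeBrun \cite{lebrun:96}, the Barlow surface has $y>0$, although it is homeomorphic to a rational surface, for which $y=0$. In high dimensions, related invariants behave in both ways. The sign of $\si$ distinguishes $S^n$ from Hitchin's exotic spheres \cite{hitchin}, and Gromov's minimal volume depends on the smooth structure \cite{bessieres}. On the other hand, the minimal volume entropy is a homotopy invariant \cite{babenko,brunnbauer}. Our main result answers the question for $n\geq5$.

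\begin{thm}\label{mainthm}
Let $M$ and $N$ be closed connected smooth manifolds of dimension $n\geq5$. If $M$ and $N$ are homotopy equivalent, then
$$
\min(\si(M),0)=\min(\si(N),0).
$$
\end{thm}

\noindent Nothing is assumed about the fundamental group, orientability or spin structures. In particular, a negative Yamabe invariant is shared by all manifolds of the same homotopy type.

The closest earlier result is the theorem of Stolz and Jung (\cite{stolz}, \cite[Theorem 4.11]{rosenberg.stolz}; see F\"uhring \cite{fuehring} for odd primes). It says that the kernels of
$$
\Om_n^{\SO}(X)\to H_n(X;\mZ)\qquad\text{and}\qquad\Om_n^{\Spin}(X)\to ko_n(X)
$$
are represented by manifolds of positive scalar curvature. Together with Theorem \ref{surgery}, this already gives Theorem \ref{mainthm} for orientable manifolds whose universal cover is not spin. For spin manifolds it only shows that $y$ is determined by a class in $ko$-homology, and this class is not a homotopy invariant. To our knowledge the question was open when the universal cover is spin, which includes all aspherical manifolds.

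We follow the scheme of \cite[Section 7]{elsayed}, which goes back to \cite{gromov.lawson} and \cite{petean}. There, the surgery formula reduces the problem to choosing a good representative of a bordism class, and the part of the class that obstructs positive scalar curvature is carried by a scalar-flat manifold. We have to do this over an arbitrary space $X$, for the whole kernel of $\Om_n^{\Spin}(X)\to H_n(X;\mZ)$. Two things have to change.
\begin{itemize}
\item At the prime $2$, this kernel is not described by products with a fixed list of scalar-flat manifolds. We use instead manifolds with an $\cF$-structure in the sense of Cheeger and Gromov. They satisfy $y=0$ by a theorem of Paternain and Petean.
\item The decomposition that we find holds in spin$^c$ bordism, where the surgery formula does not apply. To return to spin bordism we remove the zero set of a section of the determinant line bundle. This set has codimension two, so that Theorem \ref{surgery} says nothing about its removal. We show that it can be chosen invariant under the $\cF$-structure, and that its removal then produces a new $\cF$-structure.
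\end{itemize}
The outcome is Theorem \ref{principal}. It also shows that $y$ is often determined by much less than the homotopy type. Put $\pi=\pi_1(M)$ and $w=w_1(M)$, and let $[M]_\pi\in H_n(\pi;\mZ^w)$ be the image of the fundamental class. One calls $M$ \emph{inessential} if $[M]_\pi=0$.

\begin{corollary}\label{cor.homology}
Let $M$ and $N$ be closed and connected of dimension $n\geq5$. Assume either that both are spin, or that both have non-spin universal cover.
\begin{enumerate}
\item If an isomorphism of fundamental groups preserves $w$ and sends $[M]_\pi$ to $\pm[N]_\pi$, then $y(M)=y(N)$.
\item If $M$ is inessential, then $\si(M)\geq0$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor.abelian}
Let $M$ be closed, connected and orientable of dimension $n\geq5$. Assume that $M$ is spin or that its universal cover is not spin. If $\pi_1(M)$ is abelian, or is finite with abelian Sylow subgroups, then $\si(M)\geq0$.
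\end{corollary}

\noindent Let us add three comments.\\
$\bullet$ A spin manifold of dimension $n\geq5$ has $\si\geq0$ as soon as its fundamental group has homological dimension less than $n$, or as soon as it is a fibre bundle with simply connected fibres of positive dimension.\\
$\bullet$ For the manifolds it concerns, Corollary \ref{cor.abelian} removes the assumption of odd order from Theorem \ref{known}.\\
$\bullet$ We do not decide whether $\si\geq0$ for all finite fundamental groups. Also, for non-spin manifolds with spin universal cover, we obtain Corollary \ref{cor.homology} only under the extra assumption of Remark \ref{rem.almostspin}. Theorem \ref{mainthm} has no such restriction.

\section{Surgery and twisted bordism}

\subsection{The groups $\Om_n^G(X;E)$}
In the whole paper $X$ is a smooth manifold, possibly open, with the homotopy type of a finite complex, and maps to $X$ are smooth. Every finite complex is homotopy equivalent to such an $X$. Statements about $B\pi$ are reduced to this setting by passing to a large finite subcomplex.

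Let $G$ be $\Spin$ or $\SO$, and let $E$ be a real vector bundle over $X$.

\begin{definition}
A \emph{$(G,E)$-manifold} is a manifold $M$ with a map $f:M\to X$ and a $G$-structure on $TM\oplus f^*E$. The bordism group of closed $(G,E)$-manifolds of dimension $n$ is written $\Om_n^G(X;E)$, or $\Om_n^G(X)$ if $E=0$. The fundamental class defines a homomorphism
$$
e:\Om_n^G(X;E)\to H_n(X;\mZ^{w_1(E)}),\qquad e[M,f]=f_*[M].
$$
\end{definition}

\subsection{From bordisms to surgeries}

\begin{definition}
A closed connected $(G,E)$-manifold $(M,f)$ over a connected $X$ is \emph{adapted} if $f$ induces an isomorphism of fundamental groups and one of the following holds:
\begin{enumerate}
\item the universal cover of $M$ is not spin;
\item $G=\Spin$ and $w_2(E)$ vanishes on $\pi_2(X)$.
\end{enumerate}
\end{definition}

The next statement is the usual bordism argument of \cite{gromov.lawson,rosenberg.stolz}. We recall the proof.

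\begin{prop}\label{bordism}
Let $(M,f)$ be adapted, of dimension $n\geq5$. If a closed $(G,E)$-manifold $P$ has the same class in $\Om_n^G(X;E)$, then $y(M)\leq y(P)$.
\end{prop}

\begin{proof}
Let $W$ be a $(G,E)$-bordism between $M$ and $P$. Finitely many surgeries of dimension $0$ and $1$ in its interior, compatible with the $(G,E)$-structure, make $W$ connected with $\pi_1(W)\cong\pi_1(X)\cong\pi_1(M)$. Then $\pi_2(W,M)$ is a finitely generated $\mZ[\pi_1(M)]$-module and a quotient of $\pi_2(W)$.

Its generators can be represented by spheres in $W$ on which $w_2(W)$ vanishes. In case (2) this holds for every sphere. In case (1) we add to a generator, if necessary, a sphere of $M$ on which $w_2\neq0$. Since $\dim W\geq6$, these spheres can be taken embedded and disjoint. Their normal bundles are trivial, and surgery on them makes $(W,M)$ $2$-connected.

By \cite{wall:71}, $W$ is now built from $M$ with handles of index at least $3$. Dually, it is built from $P$ with handles of index at most $n-2$. A handle of index $0$ adds a sphere, for which $y=0$. The other handles are surgeries of dimension at most $n-3$, so Theorem \ref{surgery} applies.
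\end{proof}

\section{$\cF$-structures}

\subsection{Definition of the subgroup $\cF_n^G(X;E)$}
We use the notion of Cheeger and Gromov \cite{cheeger.gromov} in the form of \cite[Section 5]{paternain.petean}. Fixed points are allowed.

\begin{definition}
An \emph{$\cF$-structure} on a manifold consists of a finite open cover $(U_i)$, finite Galois coverings $\widetilde U_i\to U_i$, and smooth actions of tori $T_i$ of positive dimension on $\widetilde U_i$, such that:
\begin{itemize}
\item each action has finite kernel on every component of $\widetilde U_i$;
\item the deck group of $\widetilde U_i$ normalizes the action, through automorphisms of $T_i$;
\item every intersection $U_{i_1}\cap\dots\cap U_{i_l}$ is invariant under $T_{i_1},\dots,T_{i_l}$, and these actions lift to commuting actions on the fibre product of the coverings over it.
\end{itemize}
A subset, a map or a metric is \emph{invariant} if its pull-back to each $\widetilde U_i$ is $T_i$-invariant.
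\end{definition}

\begin{thm}[Paternain--Petean \cite{paternain.petean}]\label{pp}
A closed manifold $P$ of dimension at least $3$ with an $\cF$-structure satisfies $y(P)=0$.
\end{thm}

\noindent An $\cF$-structure on a closed manifold has an invariant metric, after shrinking the $U_i$ \cite[Section 1]{cheeger.gromov}. A regular level set of an invariant function, with values in $\mR$ or $S^1$, inherits an $\cF$-structure. Indeed, an element of $T_i$ which fixes an open piece of the level set has differential equal to the identity there, so it acts trivially on a component of $\widetilde U_i$.

\begin{definition}
We denote by $\cF_n^G(X;E)\subset\Om_n^G(X;E)$ the subgroup of the classes $[P,f]$ such that $P$ has an $\cF$-structure for which $f$ is invariant.
\end{definition}

\subsection{Invariant transversality}
Let $Y$ be either the total space of $E$ or its fibrewise compactification $S(E\oplus\mR)$.

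\begin{lemma}\label{transverse}
Let $P$ be a closed manifold with an $\cF$-structure and let $f:P\to Y$ be invariant. There is a section $a$ of $E$ such that $f$ is transverse to the graph of $a$, and the preimage $Z$ of this graph is invariant and inherits an $\cF$-structure.
\end{lemma}

\begin{proof}
The components of the fixed sets in $\widetilde U_i$ of the circle subgroups of $T_i$ form a countable family of submanifolds of positive codimension. Take a finite-dimensional space of sections which spans every fibre of $E$. By Sard's theorem, the graph of almost every section in this space is transverse to $f$ and to the restrictions of $f$ to all these submanifolds. The preimage $Z$ is invariant because $f$ is. Each fixed set meets it in positive codimension, so the restricted actions have finite kernel on each component.
\end{proof}

\noindent In particular, if $f:P\to X$ is invariant, then $f^*E$ has a section transverse to zero with invariant zero set.

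\subsection{$\HP^2$-bundles}
Let $K=\mathrm{PSp}(3)$ act on $\HP^2$. The universal $\HP^2$-bundle over $BK$ has a spin vertical tangent bundle \cite{stolz}. Taking total spaces therefore defines the transfer
$$
\Psi:\Om_{n-8}^{\Spin}(BK\times X)\to\Om_n^{\Spin}(X),
$$
and similarly in spin$^c$ bordism. The map from the total space to $X$ factors through the base.

\begin{lemma}\label{hp2}
In spin and in spin$^c$ bordism, every class in the image of $\Psi$ is represented by an $\HP^2$-bundle $P\to N$ with an $\cF$-structure for which the projection is invariant.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $K$ and let $K'$ be its normalizer. Since $\chi(K/K')=1$, the Becker--Gottlieb transfer \cite{becker.gottlieb} shows that $BK'\times X\to BK\times X$ is onto in every homology theory. We may thus assume that the structure group is $K'$. Over the associated covering of $N$, whose group is the Weyl group $K'/T$, the structure group reduces to $T$. As $T$ is abelian, it acts on the fibres of the pulled-back bundle, and the Weyl group normalizes this action. This is an $\cF$-structure with one open set.
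\end{proof}

\section{Removing a submanifold of codimension two}

We fix a smooth non-increasing function $\varphi:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and to $0$ on $[3/2,\infty)$, with $\varphi'<0$ wherever $0<\varphi<1$.

\begin{lemma}\label{drill}
Let $V$ be a compact manifold with $\partial V=M\amalg P$, let $f:V\to X$ be a map, and let $L$ be a complex line bundle over $V$. Assume that:
\begin{itemize}
\item $L|_M$ has a nowhere vanishing section $s_M$;
\item $P$ has an $\cF$-structure for which $f|_P$ is invariant;
\item $L|_P$ has a section $s_P$, transverse to zero, whose zero set is invariant.
\end{itemize}
Then there is a compact submanifold $V'\subset V$ of codimension $0$, with $\partial V'=M\amalg P'$, such that:
\begin{enumerate}
\item $s_M$ extends to a nowhere vanishing section over $V'$;
\item $P'$ has an $\cF$-structure for which $f|_{P'}$ is invariant, after a homotopy of $f$ relative to $M$.
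\end{enumerate}
\end{lemma}

\begin{proof}
Choose a collar $P\times[0,4)$ with coordinate $t$. After a homotopy, $f$ is independent of $t$ for $t\leq3$. Extend $s_M$ and $s_P$ to a section over $V$ which is transverse to zero and independent of $t$ for $t\leq3$. Its zero set $Z$ has codimension two, is disjoint from $M$, and has an oriented normal bundle.

Choose a metric on $V$ whose restriction to $P\times[0,3]$ is the product of an invariant metric with $dt^2$. Let $r$ be the distance to $Z$. For small $\ep$ the normal exponential map identifies $\{r<5\ep\}$ with a disc bundle over $Z$, disjoint from $M$. Let $c:V\to V$ be a smooth map, radial on these discs and equal to the identity for $r\geq4\ep$, which projects $\{r\leq3\ep\}$ to $Z$ and sends $\{r>3\ep\}$ diffeomorphically onto $V\setminus Z$. It preserves $t$ for $t\leq2$. We replace $f$ by the homotopic map $f\circ c$.

We now define an $\cF$-structure on $\{t<2\}\cup\{r<3\ep\}$. One open set is $\{r<3\ep\}$, with the circle action that rotates the normal discs. The others are the sets $c^{-1}(U_i\times[0,2))$, with the coverings pulled back by $c$. On these coverings $T_i$ acts as follows. Where $r>3\ep$, we transport the given action by $c$. Where $r\leq3\ep$, we use its differential on the normal bundle of $Z$. The given action is isometric and preserves $Z$. It is thus linear in normal coordinates near $Z$, and commutes there with radial maps. Hence the two definitions fit together smoothly, and $c$ is equivariant.

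The new actions of the $T_i$ satisfy the compatibility conditions because the old ones do. Inside $\{r<3\ep\}$ their domains are unions of normal discs, over each of which the coverings are trivial, so the rotation lifts. The $T_i$ act there by orientation-preserving isometries between the discs, so they commute with the rotation. Finally, $f\circ c$ is invariant under all these actions.

The function
$$
\rho=\varphi(t)+\varphi(r/\ep),
$$
where $\varphi(t)$ is extended by $0$ outside the collar, is smooth and invariant. Since $dt$ and $dr$ are independent where both terms vary, $1/2$ is a regular value. We set $V'=\{\rho\leq1/2\}$ and $P'=\{\rho=1/2\}$. Then $V'$ is disjoint from $Z$ and from $P$, which gives (1). The level set $P'$ lies in $\{t<2\}\cup\{r<3\ep\}$, which gives (2).
\end{proof}

\section{Invariant divisors on spin$^c$ manifolds}

\begin{definition}
A closed spin$^c$ manifold $P$ with a map $f:P\to X$ is \emph{admissible} if it has an $\cF$-structure for which $f$ is invariant, and its determinant line bundle has a section, transverse to zero, with invariant zero set.
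\end{definition}

\begin{prop}\label{admissible}
If a spin manifold $(M,f)$ is spin$^c$ bordant over $X$ to an admissible manifold, then $[M,f]\in\cF_n^{\Spin}(X)$.
\end{prop}

\begin{proof}
A spin structure amounts to a spin$^c$ structure with a trivialization of its determinant line bundle. Apply Lemma \ref{drill} to the determinant line bundle of the bordism. Then $V'$ is a spin bordism from $M$ to $P'$.
\end{proof}

Disjoint unions of admissible manifolds are admissible. So are the bundles of Lemma \ref{hp2}, since their determinant line bundle is pulled back from the base. We need two more families. From now on, $\CP^1$ has the spin$^c$ structure with determinant $\cO(2)$, and $\CP^2$ has the one with determinant $\cO(1)$.

\begin{lemma}\label{product}
Let $F$ be $\CP^1$ or $\CP^2$, and let $N$ be a closed spin$^c$ manifold with a map $f:N\to X$. After a homotopy of $f$, the product $F\times N\to N\to X$ is admissible.
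\end{lemma}

\begin{proof}
Let the circle act on $F$ by rotating the last homogeneous coordinate. Put $D_F=\{0,\infty\}$ if $F=\CP^1$, and let $D_F$ be the fixed line if $F=\CP^2$. In both cases $D_F$ is the zero set of a transverse section $s_F$ of the determinant line bundle $L_F$. Let $D_N$ be the zero set of a transverse section $s_N$ of the determinant line bundle $L_N$ of $N$.

We identify neighbourhoods of $D_F$ and $D_N$ with the disc bundles $\{|z|<2\}\subset L_F|_{D_F}$ and $\{|z'|<2\}\subset L_N|_{D_N}$. We can arrange that $s_F=z$ and $s_N=z'$ on them, that the circle acts on $z$ by scalar multiplication with weight $\pm1$, and that $f$ is constant on each $z'$-disc.

The section $s_F\otimes s_N$ is transverse to zero except along $D=D_F\times D_N$. Consider the bidisc bundle $U_1=\{|z|<2,\ |z'|<2\}$ over $D$, and write $p\in D$ for the base point. On $U_1$ we replace the section by
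$$
s=z\otimes z'-\chi(|z|,|z'|)\,a(p).
$$
Here $\chi$ is a cut-off function, equal to $1$ near $(0,0)$ and supported in $[0,1)^2$, and $a$ is a small section of $(L_F\otimes L_N)|_D$ transverse to zero.

The new section is transverse to zero. At a zero with $z=z'=0$, this follows from the transversality of $a$. Elsewhere in the region where $\chi$ is identically $1$, the derivative in $(z,z')$ is onto. On the rest of the support of $\chi$, which stays away from $z=z'=0$, this derivative is onto if $a$ is small enough.

Let $U_2$ be the complement of $\{|z|\leq1,\ |z'|\leq1\}$ in $F\times N$. On $U_2$ we use the circle action on $F$. On $U_1$ we use
$$
\lambda\cdot(z,z')=(\lambda z,\lambda^{-1}z'),\qquad\lambda\in S^1.
$$
The two actions preserve $U_1\cap U_2$ and commute there. Each of them preserves $f$ and the zero set of $s$ on its own domain.
\end{proof}

\noindent The action on $U_1$ is the usual symmetry of the smoothing of a node. Such actions appear in the $\cF$-structures that Paternain and Petean \cite{paternain.petean} construct on elliptic surfaces.

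\section{Main Theorem}

Theorem \ref{mainthm} will follow from

\begin{thm}\label{principal}
Let $G$ be $\Spin$ or $\SO$. For every $X$, every $E$ and every $n\geq1$, the kernel of
$$
e:\Om_n^G(X;E)\to H_n(X;\mZ^{w_1(E)})
$$
is contained in $\cF_n^G(X;E)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $h:N\to M$ be a homotopy equivalence. Take $X=M$ and $G=\Spin$, and let $E$ be the normal bundle of an embedding of $M$ in a Euclidean space. Then $(M,\mathrm{id})$ is a $(\Spin,E)$-manifold. It is adapted, because $w_2(E)$ vanishes on $\pi_2(M)$ when the universal cover of $M$ is spin.

By Wu's formula, $h$ preserves Stiefel--Whitney classes. Hence $TN\oplus h^*E$ has a spin structure. We choose its orientation so that $h_*[N]=[M]$ in $H_n(M;\mZ^{w_1(E)})\cong\mZ$. Theorem \ref{principal} gives
$$
[M,\mathrm{id}]=[N,h]+[P,f],
$$
where $P$ has an $\cF$-structure. Proposition \ref{bordism} and Theorem \ref{pp} yield
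$$
y(M)\leq y(N)+y(P)=y(N).
$$
The opposite inequality follows by exchanging $M$ and $N$.
\end{proof}

The rest of this section proves Theorem \ref{principal}.

\subsection{A preliminary result}

\begin{prop}\label{decomposition}
Let $x\in\Om_n^{\Spin}(X)$ satisfy $e(x)=0$. Then the image in $\Om_n^{\Spinc}(X)$ of some odd multiple of $x$ has the form
$$
[\CP^1]\times x_1+[\CP^2]\times x_2+\Psi(x_3),
$$
with $x_1\in\Om_{n-2}^{\Spinc}(X)$, $x_2\in\Om_{n-4}^{\Spinc}(X)$ and $x_3\in\Om_{n-8}^{\Spinc}(BK\times X)$.
\end{prop}

In the proof all spectra are localized at $2$. We denote by $\alpha:\MSpin\to ko$ and $\alpha^c:\MSpinc\to ku$ the Atiyah--Bott--Shapiro orientations. They are multiplicative and compatible with complexification. Let $C=S^0\cup_\eta e^2=\Sigma^{-2}\CP^2$. We use the following known facts.
\begin{enumerate}
\item[(a)] (Stolz \cite{stolz}.) For every space $Y$, the sequence
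$$
\Om_{m-8}^{\Spin}(BK\times Y)\xrightarrow{\ \Psi\ }\Om_m^{\Spin}(Y)\xrightarrow{\ \alpha\ }ko_m(Y)\to0
$$
is exact at $2$. The transfer $\Psi$ is induced by a map $\Sigma^8BK_+\to\MSpin$ and the product of $\MSpin$.
\item[(b)] (Wood and Bott; see \cite{bruner.greenlees}.) Complexification extends to an equivalence of $ko$-modules $ko\wedge C\simeq ku$. Multiplication by the Bott class $\beta$ gives a cofibre sequence $\Sigma^2ku\to ku\to H\mZ$.
\item[(c)] (See \cite{stong}.) In degrees $0,\dots,4$, the spin$^c$ bordism groups are $\mZ,0,\mZ,0,\mZ^2$. The group in degree $2$ is generated by $[\CP^1]$, and $\alpha^c[\CP^1]=\beta$. In degree $4$, an isomorphism with $\mZ^2$ is given by the signature and the index $(c_1^2-\mathrm{sign})/8$.
\end{enumerate}
With our convention, $\CP^2$ has signature $1$ and index $0$. So (c) shows that the homotopy fibre of $\alpha^c$ is $3$-connected, and that its fourth homotopy group is generated by $[\CP^2]$.

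\begin{proof}[Proof of Proposition \ref{decomposition}]
We identify $ko\wedge C$ with $ku$. The map $C\to ku$ lifts to $j_0:C\to\MSpinc$, which is the unit on the bottom cell. Let
$$
j:\MSpin\wedge C\to\MSpinc
$$
be its $\MSpin$-linear extension. Then $\alpha^c\circ j=\alpha\wedge1$. If $i:\MSpin\to\MSpin\wedge C$ is the inclusion of the bottom cell, $j\circ i$ is the forgetful map.

By (a), $\alpha$ is an isomorphism on homotopy groups in degrees at most $7$. The map $\Sigma^2C\to ku$ given by multiplication by $\beta$ therefore lifts to $b_0:\Sigma^2C\to\MSpin\wedge C$. Its $\MSpin$-linear extension
$$
b:\Sigma^2\MSpin\wedge C\to\MSpin\wedge C
$$
satisfies $(\alpha\wedge1)\circ b=\beta\cdot(\alpha\wedge1)$.

The two maps $j\circ b_0$ and $[\CP^1]\cdot j_0$ from $\Sigma^2C$ to $\MSpinc$ agree after composition with $\alpha^c$. Their difference lifts to the fibre of $\alpha^c$, so it factors through the collapse $q:\Sigma^2C\to S^4$ onto the top cell. It thus equals $m[\CP^2]\circ q$ for some $m\in\mZ_{(2)}$. Extending linearly, we obtain
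\begin{equation}\label{jb}
j(bz)=[\CP^1]\times j(z)+m\,[\CP^2]\times q(z)
\end{equation}
for every $z\in(\MSpin\wedge C)_{n-2}(X)$, where $q(z)\in\MSpin_{n-4}(X)$.

Now $(\MSpin\wedge C)_*(X)$ is, up to a shift of degree, a natural direct summand of $\MSpin_*(\CP^2\times X)$. So (a) gives the exact sequence
\begin{equation}\label{exact}
(\MSpin\wedge C)_{*-8}(BK\times X)\xrightarrow{\ \Psi\ }(\MSpin\wedge C)_*(X)\to ku_*(X)\to0.
\end{equation}
Since $e(x)=0$, the image of $x$ in $ku_n(X)$ is $\beta z_0$ for some $z_0\in ku_{n-2}(X)$, by (b). Lift $z_0$ to $z\in(\MSpin\wedge C)_{n-2}(X)$. Then $ix-bz$ maps to zero in $ku_n(X)$, and \eqref{exact} gives
$$
ix=bz+\Psi(z')
$$
for some $z'$. We apply $j$, which commutes with $\Psi$ because it is $\MSpin$-linear, and we use \eqref{jb}. Clearing the odd denominators ends the proof.
\end{proof}

\subsection{Proof of Theorem \ref{principal}}\ \\

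\noindent\textbf{Step 1:} It suffices to treat the case $E=0$.

We may assume that $E$ has rank $k\geq1$. Put $Y=S(E\oplus\mR)$. Transverse intersection with the zero section of $E\subset Y$ defines a homomorphism
$$
\Delta:\Om_{n+k}^G(Y)\to\Om_n^G(X;E).
$$
The graph of any section of $E$ may be used in place of the zero section. By Lemma \ref{transverse}, $\Delta$ maps $\cF_{n+k}^G(Y)$ into $\cF_n^G(X;E)$.

Let $[M,f]\in\ker e$. The stable tangent bundle of $\widehat M=S(f^*E\oplus\mR)$ is the pull-back of $TM\oplus f^*E$. So $\widehat M$ defines a class in $\Om_{n+k}^G(Y)$, and $\Delta[\widehat M]=\pm[M,f]$. The homology class $e[\widehat M]$ is the image of $f_*[M]$ under the Gysin homomorphism of $Y\to X$, hence is zero. The theorem for $(Y,0)$ therefore implies the theorem for $(X,E)$.

From now on $E=0$, and $x\in\Om_n^G(X)$ satisfies $e(x)=0$.\\

\noindent\textbf{Step 2:} Some multiple $2^{r}x$ belongs to $\cF_n^G(X)$.

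Spin and oriented bordism agree after inverting $2$, so we may take $G=\Spin$. We argue as in \cite{rosenberg.stolz,fuehring}, with $\cF$-structures in place of metrics. The ring $\Om_*^{\Spin}[\frac12]$ is polynomial on generators $P_1,P_2,\dots$ with $\dim P_i=4i$. By Kreck and Stolz \cite[Section 4]{kreck.stolz}, one can take for $P_1$ the $K3$ surface and choose the other generators in the image of $\Psi$. Being an elliptic surface, $P_1$ has an $\cF$-structure \cite{paternain.petean}. By Lemma \ref{hp2}, we may assume that all the $P_i$ have one.

Fix $l$ with $4l\geq n$, and consider spin bordism with Baas--Sullivan singularities $P_1,\dots,P_l$ \cite{baas}. These classes form a regular sequence in $\Om_*^{\Spin}[\frac12]$. After inverting $2$, the coefficients of this theory are therefore $\mZ[\frac12]$ in degree $0$, and zero in degrees $1,\dots,4l+3$. So the fundamental class identifies its $n$-th group with $H_n(X;\mZ[\frac12])$.

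It follows that a representative $(M,f)$ of some $2^rx$ bounds in this theory. This means that there are a compact spin manifold with corners $W$, with
$$
\partial W=M\amalg(\partial_1W\cup\dots\cup\partial_lW),
$$
mutually compatible decompositions
$$
\bigcap_{i\in I}\partial_iW\cong B_I\times\prod_{i\in I}P_i\qquad(\emptyset\neq I\subset\{1,\dots,l\}),
$$
and an extension of $f$ to $W$ which is constant along the factor $P_i$ on $\partial_iW$.

Choose collars $W_i=\partial_iW\times[0,2)$, with coordinates $t_i$, compatible with one another and with these decompositions. We can take $f$ smooth and constant along $P_i$ on the whole of $W_i$. The $\cF$-structure of $P_i$ gives one on $W_i$. On an intersection of collars these structures act on different factors. Together they form an $\cF$-structure on $\bigcup_iW_i$, for which $f$ and the $t_i$ are invariant. The regular level set
$$
P=\Big\{\sum_i\varphi(t_i)=\tfrac12\Big\}
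$$
inherits this structure, and $\{\sum_i\varphi(t_i)\leq\frac12\}$ is a spin bordism over $X$ from $M$ to $P$.\\

\noindent\textbf{Step 3:} Some odd multiple of $x$ belongs to $\cF_n^G(X)$.\\

\noindent\textbf{Case 1:} $G=\Spin$.

By Lemmas \ref{product} and \ref{hp2}, each of the three terms in Proposition \ref{decomposition} has an admissible representative. The claim follows from Proposition \ref{admissible}.\\

\noindent\textbf{Case 2:} $G=\SO$.

We localize at $2$ and use the following results of Wall and Milnor \cite{wall:60,stong}.
\begin{itemize}
\item $\mathrm{MSO}$ is a wedge of Eilenberg--MacLane spectra. In particular, oriented bordism maps onto homology.
\item $\Om_q^{\SO}$ is a sum of copies of $\mZ_{(2)}$, generated by products of even-dimensional complex projective spaces, and of copies of $\mZ/2$.
\item Every torsion class is represented by a regular fibre of a map $u:W\to S^1$, where $W$ is closed and $u$ induces $w_1(W)$. One can take for $W$ a disjoint union of products of complex projective spaces, of orientable Dold manifolds $(S^a\times\CP^b)/(\mZ/2)$ with $b\geq2$, and of the mapping tori of the latter for a reflection of $S^a$. The map $u$ is then the product of the projections of the mapping tori.
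\end{itemize}
Real rotations of $\CP^b$ commute with complex conjugation. Hence $W$ has a circle action which is non-trivial on each component and preserves $u$.

The skeleta of $X$ filter $\ker e$, with quotients $H_p(X;\Om_q^{\SO})$ for $p+q=n$ and $q>0$. If a manifold is mapped to the $p$-skeleton, its class in this quotient is the cellular cycle which assigns to each $p$-cell the preimage of a generic point. By induction on $p$, it is enough to realize generators of these quotients by elements of $\cF_n^{\SO}(X)$.

Consider first a free summand of $\Om_q^{\SO}$, generated by a product $F$ of projective spaces. Represent a given class of $H_p(X)$, up to an odd multiple, by an oriented manifold $N$. Then $N\times F$, with a circle action on $F$, realizes the corresponding element.

Consider next a summand $\mZ/2$, generated by a fibre of $u:W\to S^1$, and let $\xi\in H_p(X;\mZ/2)$. The map
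$$
\widetilde\Om_{p+1}^{\SO}(\RP^2\wedge X_+)\to\widetilde H_{p+1}(\RP^2\wedge X_+)=H_p(X;\mZ/2)
$$
is onto, and $\RP^2$ is the Thom space of the M\"obius bundle over $S^1$. So $\xi$ is represented by a closed manifold $N\to X$ whose $w_1$ is induced by a map $v:N\to S^1$. Let $Z\subset N\times W$ be a regular fibre of the product $vu:N\times W\to S^1$. Since $vu$ induces $w_1(N\times W)$, the manifold $Z$ is orientable. It inherits the circle action of $W$, and the map $Z\to N\to X$ is invariant. A generic fibre of $Z\to N$ is a regular fibre of $u$. Thus $Z$ realizes $\xi$ in this summand.\\

\noindent\textbf{Step 4:} Conclusion.

The subgroup $\cF_n^G(X)$ contains $2^rx$ and an odd multiple of $x$. It therefore contains $x$. \qed

\section{Some applications}

\subsection{Dependence on the fundamental class}

\begin{prop}\label{compare}
Let $(M,f)$ be an adapted $(G,E)$-manifold of dimension $n\geq5$, and let $(N,h)$ be any closed $(G,E)$-manifold, possibly empty. If $f_*[M]=h_*[N]$, then $y(M)\leq y(N)$.
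\end{prop}

\begin{proof}
By Theorem \ref{principal}, $M$ is bordant to $N\amalg P$, where $P$ has an $\cF$-structure. Apply Proposition \ref{bordism} and Theorem \ref{pp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.homology}]
Choose a model of $B\pi$ with finite $2$-skeleton. Take for $X$ a thickening of a finite subcomplex which contains this skeleton and the images of $M$ and $N$, and in which the assumed homological relation holds. In the spin case put $G=\Spin$ and $E=0$. In the other case put $G=\SO$, and let $E$ be the line bundle with $w_1(E)=w$. Both manifolds are adapted. After reversing an orientation if necessary, (1) follows by applying Proposition \ref{compare} in both directions. For (2), apply it with $N=\emptyset$.
\end{proof}

\begin{remark}\label{rem.almostspin}
The same proof works for non-spin manifolds with spin universal cover, provided that they are $(\Spin,E)$-manifolds for some vector bundle $E$ over $B\pi$. We have not treated the case in which no such bundle exists.
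\end{remark}

\begin{remark}
Let $h:N\to M$ be a map of degree one between closed connected oriented manifolds of dimension $n\geq5$. Taking $X=M$ in Proposition \ref{compare}, we get $y(M)\leq y(N)$ whenever $h^*w_2(M)=w_2(N)$ or the universal cover of $M$ is not spin.
\end{remark}

\subsection{Abelian fundamental groups}
In the next statement the map to $BA$ is no longer required to be invariant.

\begin{prop}\label{abelian}
Let $A$ be a finitely generated abelian group, let $G$ be $\Spin$ or $\SO$, and let $n\geq1$. Every class of $\Om_n^G(BA)$ is represented by a manifold with an $\cF$-structure.
\end{prop}

\begin{proof}
Write $A=\mZ/q_1\times\dots\times\mZ/q_l\times\mZ^k$, and put $X=(\CP^m)^l$ with $m$ large. For $i\leq l$, let $L_i$ be the pull-back of $\cO(q_i)$ from the $i$-th factor. Let $L_{l+1},\dots,L_{l+k}$ be trivial line bundles. The fibre product $X'$ of their unit circle bundles is a product of lens spaces and of a $k$-torus, and it approximates $BA$. A map to $X'$ is a map to $X$ together with unit sections of the pull-backs of all the $L_i$.

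Let $M\to X'$ represent the given class. The generators of $H^2(X;\mZ)$ pull back to torsion classes on $M$. They generate the cohomology ring of $X$, and $H_n(X;\mZ)$ is free. So the image of $[M]$ in $H_n(X;\mZ)$ is zero. Theorem \ref{principal} gives a $G$-bordism $V_0$ over $X$ from $M$ to a manifold $P_0$ with an $\cF$-structure for which the map to $X$ is invariant.

By Lemma \ref{transverse}, we can apply Lemma \ref{drill} to the pull-back of $L_1$. We get a $G$-bordism $V_1\subset V_0$ from $M$ to a manifold $P_1$, over which the section of $L_1$ extends without zeros. Again $P_1$ has an $\cF$-structure for which the map to $X$ is invariant. We can therefore repeat the construction with $L_2,\dots,L_{l+k}$. All the sections extend over the last bordism $V_{l+k}$, which is then a bordism over $X'$ from $M$ to $P_{l+k}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.abelian}]
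Take $G=\Spin$ if $M$ is spin, and $G=\SO$ otherwise. If $\pi$ is finite, the transfer shows that $\Om_n^G(B\pi)$ is generated by the images of the bordism groups of its Sylow subgroups. So under either assumption on $\pi$, Proposition \ref{abelian} shows that $M$ is $G$-bordant over $B\pi$ to a manifold $P$ with an $\cF$-structure. Proposition \ref{bordism} and Theorem \ref{pp} give $y(M)\leq y(P)=0$, that is, $\si(M)\geq0$.
\end{proof}

\end{document}
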